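\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\intgr}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Superlinear Resonance Counts for Infinite-Area Hyperbolic Surfaces with Arithmetic Subgroups}
\author{Claude}
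\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The fractal Weyl conjecture predicts that a convex co-compact hyperbolic surface with critical exponent $\delta$ has about $T^{1+\delta}$ resonances of height at most $T$ in a wide vertical strip. The published lower bounds for this count are sublinear in $T$. We prove a lower bound $T^{1+c}$, with $c>0$ and for all large $T$, for every surface whose fundamental group contains a subgroup of arithmetic type with critical exponent at least $3/4$. If the whole group is of arithmetic type and $\delta>1/2$, we obtain the lower bound $T^{2\delta-1/2}$. Consequently, every moduli space of large genus, with arbitrary funnel widths, contains a family of bounded codimension on which the count is at least $T^{3/2-\epsilon}$. The proofs combine the explicit formula for the Selberg zeta function with test functions that oscillate in step with the traces of the subgroup.
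\end{abstract}

\tableofcontents

\section{Introduction}

Let $\M_{g,n}(L_1,\dots,L_n)$ denote the moduli space of oriented hyperbolic surfaces of genus $g$ with $n\geq1$ funnels of widths $L_1,\dots,L_n$ and no cusps, where $2g+n\geq3$. A surface $X$ in this space is a quotient $\Gamma\backslash\HH$ by a non-elementary convex co-compact Fuchsian group. We write $\delta\in(0,1)$ for the \emph{critical exponent} of $\Gamma$, which is also the Hausdorff dimension of its limit set. Throughout, $X$, $\Gamma$ and $\delta$ have these meanings.

The resolvent $(\Delta_X-s(1-s))^{-1}$ continues meromorphically to the complex plane \cite{MM87,GZ95}. Its poles, repeated according to multiplicity, form the \emph{resonance set} $\Res(X)$. We study the counting function
\begin{equation}
N_X(\sigma,T)=\#\{s\in\Res(X):\re(s)\geq\sigma,\ |\im(s)|\leq T\}.
\end{equation}
The basic upper bound is the following.

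\begin{theorem}[Guillop\'e-Lin-Zworski \cite{GLZ04}]
\label{glz}
For each $\sigma\in\reals$, the number of resonances with $\re(s)\geq\sigma$ and $|\im(s)-\tau|\leq1$ is $O((1+|\tau|)^\delta)$. In particular, $N_X(\sigma,T)=O(T^{1+\delta})$ for $T\geq1$.
\end{theorem}

The \emph{fractal Weyl conjecture} \cite{LSZ03,MZ17} asserts that the exponent $1+\delta$ is attained when $\sigma$ is sufficiently negative. Even the qualitative part of this prediction has been out of reach. A hyperbolic cylinder has linearly many resonances in a wide strip, and to our knowledge the literature contains no convex co-compact hyperbolic surface that is proved to have more. The best general result, due to Guillop\'e-Zworski \cite{GZ99}, says that $N_X(\sigma,T)$ is not $O(T^{1-\epsilon})$ if $\sigma$ is sufficiently negative in terms of $\epsilon$.

The same linear growth appears in the theory of resonance chains. When the funnels of $X$ are wide, the low-lying resonances of $X$ are approximated by those of a finite metric graph \cite{TW15,LMPT24,HT25}, and such a graph has only $O(T)$ resonances up to height $T$. The purpose of this paper is to show that a large class of surfaces has more resonances than any such model, by a power of $T$.

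\subsection{Main Results}

Our results depend on two notions.

\begin{definition}
A subgroup $\Gamma_0\leq\Gamma$ is \emph{of arithmetic type} if it is finitely generated, non-elementary, and contained in some arithmetic Fuchsian group. We write $\delta_0\leq\delta$ for its critical exponent.
\end{definition}

No arithmetic condition is imposed on $\Gamma$ itself, and $\Gamma_0$ may have infinite index in $\Gamma$.

\begin{definition}
A number $b\in(0,1/2]$ is \emph{admissible} for $X$ if only finitely many resonances satisfy $\re(s)>b$.
\end{definition}

The value $b=1/2$ is always admissible. By a theorem of Bourgain-Dyatlov \cite{BD18}, so is some $b<1/2$, depending on $X$.

\begin{theorem}
\label{mainresult}
Suppose that $\Gamma$ has a subgroup of arithmetic type with $\delta_0\geq3/4$. Then there exist $c>0$ and $\sigma\in\reals$ such that
\begin{equation}
N_X(\sigma,T)\geq T^{1+c}
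\end{equation}
for all sufficiently large $T$. If $\delta_0>3/4$, then $c$ and $\sigma$ can be chosen to depend only on $\delta_0$.
\end{theorem}

The constant $c$ produced by the proof is small. When $\delta_0$ is close to $\delta$, a different argument gives a much larger exponent in a narrow strip.

\begin{theorem}
\label{explicit}
Suppose that $\Gamma$ has a subgroup of arithmetic type with $\delta_0>1/2$. Let $b$ be admissible, and set $\lambda=1+2(\delta-\delta_0)$. Then for every $\sigma<\delta_0-\lambda(1+2\delta)/4$ and all sufficiently large $T$,
\begin{equation}
N_X(\sigma,T)\gg T^{\frac12+\frac{2(\delta_0-b)}{\lambda}}.
\end{equation}
In particular, if $\Gamma$ is itself of arithmetic type and $\delta>1/2$, then
\begin{equation}
\label{arithbound}
N_X(\sigma,T)\gg T^{2\delta-\frac12}\qquad\text{for every }\sigma<\frac{\delta}{2}-\frac14.
\end{equation}
\end{theorem}

With $b=1/2$, the exponent in Theorem \ref{explicit} exceeds $1$ exactly when $6\delta_0>3+2\delta$. This holds whenever $\delta_0\geq5/6$.

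For subgroups of the standard arithmetic groups, we can also show that these resonances occur at every height.

\begin{theorem}
\label{windows}
Suppose that $\delta>1/2$ and that $\Gamma$ is contained in a group derived from a quaternion algebra, such as $PSL_2(\intgr)$. Let $b$ be admissible, and fix $\sigma<\frac\delta2-\frac14$ and $\frac{2-\delta}{1+\delta}<\theta\leq1$. Then for all sufficiently large $T$ and all $H\in[T^\theta,T]$,
\begin{equation}
\#\{s\in\Res(X):\re(s)\geq\sigma,\ T\leq\im(s)\leq T+H\}\gg H\,T^{2\delta-\frac12-2b}.
\end{equation}
\end{theorem}

Thus the average number of resonances per unit height in every such window is bounded below by a multiple of $T^{2\delta-3/2}$, and above by a multiple of $T^\delta$.

\begin{remark}
These theorems do not prove the fractal Weyl conjecture. As $\delta\to1$, the exponent in (\ref{arithbound}) tends to $3/2$, while the conjectured exponent tends to $2$. They also say nothing about surfaces with $\delta\leq1/2$, which include those whose spine graphs have only long edges. Jakobson-Naud \cite{JN12} conjectured that every $b\in(\delta/2,1/2]$ is admissible. With that input, the exponent in (\ref{arithbound}) would improve to $\delta+\frac12-\epsilon$, which is superlinear for every $\delta>1/2$. We do not use this conjecture.
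\end{remark}

\subsection{Surfaces with Prescribed Funnel Widths}

The hypothesis of Theorem \ref{explicit} concerns only a subgroup. It therefore survives any deformation of $X$ that leaves a suitable subsurface unchanged.

\begin{corollary}
\label{moduli}
For every $\epsilon>0$ there exists $g_0$ with the following property. For all $g\geq g_0$, $n\geq1$ and $L_1,\dots,L_n>0$, the space $\M_{g,n}(L_1,\dots,L_n)$ contains a real-analytic family of codimension $6g_0-6$, every member $X$ of which satisfies
\begin{equation}
N_X(\tfrac14-\epsilon,T)\geq T^{\frac32-\epsilon}
\end{equation}
for all sufficiently large $T$.
\end{corollary}

The family is obtained by fixing $6g_0-6$ Fenchel-Nielsen coordinates. If some $\cosh(L_h/2)$ is transcendental, then no member of it has a fundamental group of arithmetic type.

\subsection{From Integer Lengths to Integer Traces}

We briefly describe the idea of the proofs. Write $e(y)=e^{2\pi iy}$. If a metric graph has integer edge lengths, then $e(l)=1$ on its entire length spectrum. The function $e(l)$ has a single frequency, and the result is an exact periodicity of the resonance set. This is the source of the resonance chains in \cite{HT25}.

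For $\Gamma\leq PSL_2(\intgr)$, the integers are the traces, so it is the function $e(2\cosh(l/2))$ that equals $1$ on the length spectrum. Cut this function off to the range where the trace has size $x$, and insert it into the explicit formula. On the geometric side there is no cancellation, and the total has size $x^{2\delta}$. On the spectral side, the frequency of the test function sweeps through an interval of length comparable to $x$, and its transform has size only $x^{-1/2}$. Each resonance with $\re(s)\leq1/2$ thus contributes $O(x^{1/2})$. At least a multiple of $x^{2\delta-1/2}$ resonances of height comparable to $x$ must then be present.

If only a subgroup is of arithmetic type, we have no information about the remaining closed geodesics. We use nonnegative test functions, so that these geodesics can be discarded. A nonnegative function has a large component at frequency zero, which mostly detects the resonance $s=\delta$, and the task is to make this component negligible. For Theorem \ref{explicit} we do so with a Fej\'er kernel in the trace variable. For Theorem \ref{mainresult} we use high moments of an exponential sum over the arithmetic lengths.

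\subsection{Background}

Fractal upper bounds for resonances originate with Sj\"ostrand \cite{JS90}, and were first proved for hyperbolic surfaces by Zworski \cite{MZ99}. Theorem \ref{glz} has since been improved for $\sigma>\delta/2$; see Dyatlov \cite{SD19}, and the recent work of Cunningham \cite{TC26} and Soares \cite{LS26}. The known lower bounds are reviewed in \cite{SD19}. The present paper was prompted by the comparisons between surfaces and graphs due to Weich \cite{TW15}, Li-Matheus-Pan-Tao \cite{LMPT24} and Talbott \cite{HT25}, although it does not use their results.

The closest earlier work is that of Jakobson-Naud, who introduced arithmetic length multiplicities into this subject by adapting a mean-square argument of Selberg. In \cite{JN10}, they treat subgroups with $\delta>3/4$ of groups derived from quaternion algebras. They find a sequence of points, in a logarithmic neighborhood of the line $\re(s)=1/2$, near which the local number of resonances is at least $|s|^{2\delta-3/2-\epsilon}$. In \cite{JN12}, they show that a group of arithmetic type with $\delta>1/2$ has infinitely many resonances with $\re(s)>\frac\delta2-\frac14-\epsilon$. The local exponent $2\delta-\frac32$, the threshold $3/4$ and the abscissa $\frac\delta2-\frac14$ are therefore all due to them.

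A lower bound along a possibly sparse sequence does not imply that $N_X(\sigma,T)$ grows even linearly. What is new here is the bound for the total count, in a fixed strip and at all large heights, and its extension to arbitrary convex co-compact groups containing the arithmetic one.

Our arithmetic tools are classical. The sparseness of arithmetic trace sets goes back at least to Luo-Sarnak \cite{LS94}. The frequencies in Lemma \ref{frequencies} come from Meyer's theory of harmonious sets \cite{YM72}. Lemma \ref{relations} is a version of the independence argument that Rudnick \cite{ZR05} used to compute higher moments for the modular surface.

\subsection{Organization}

In section two we derive the explicit formula and record three facts about the length spectrum. Section three contains the arithmetic input, and section four estimates the spectral side of the explicit formula for oscillating test functions. The main results are proved in section five.

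\subsection{Asymptotic Notation and Implicit Constants}

The expressions $f=O(g)$, $f\ll g$ and $g\gg f$ all mean that $|f|\leq Cg$ for some constant $C>0$, and $f\asymp g$ means that $f\ll g\ll f$. \textbf{Implicit constants may depend on $\Gamma$, $\Gamma_0$ and fixed parameters such as $\sigma$, $b$, $\theta$, $\eta$, $p$, $A$ and $N$. They never depend on $x$, $T$, $H$, $h$, $K$, $\alpha$ or $\tau$.}

The parameter $x$ is always assumed to be sufficiently large, and we set
$$R=2\log x,\qquad t(l)=2\cosh(l/2).$$
We fix a function $\chi\in C_c^\infty((0,1))$ with $\chi\geq0$ and $\int\chi=1$. For a compactly supported function $f$, we write
$$\hat f(s)=\int f(l)e^{sl}\,dl.$$

\section{Preliminaries}

\subsection{Zeta Functions}

Let $P_X$ be the set of oriented primitive closed geodesics on $X$. For $\re(s)>\delta$, the Selberg zeta function is given by the absolutely convergent product
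$$Z_X(s)=\prod_{\gamma\in P_X}\prod_{k\geq0}\left(1-e^{-(s+k)l(\gamma)}\right).$$
We use the following standard facts, all of which can be found in \cite{DB16}.

\begin{theorem}[Patterson \cite{SP76}, Patterson-Perry \cite{PP01}, Guillop\'e-Zworski \cite{GZ95}]
\label{zetafacts}
The function $Z_X$ extends to an entire function of order at most $2$, with $O(r^2)$ zeros in $|s|\leq r$ for $r\geq1$. Away from the nonpositive integers, its zeros are the resonances of $X$, with the same multiplicities. The zeros with $\re(s)>1/2$ are real and finite in number. If $\delta>1/2$, the largest of them is $\delta$, and it is simple.

The bottom of the $L^2$ spectrum of $\Delta_X$ is $\delta(1-\delta)$ if $\delta>1/2$, and is $1/4$ otherwise.
\end{theorem}

Sums over $\rho$ will always run over the zeros of $Z_X$, with multiplicity. In any half-plane $\re(s)\geq\sigma$, zeros and resonances differ by a finite set, so Theorem \ref{glz} applies to zeros as well.

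\subsection{The Length Measure}

\begin{definition}
The \emph{length measure} of $X$ is the positive measure $\mu_X$ on $(0,\infty)$ defined by
\begin{equation}
\int f\,d\mu_X=\sum_{\gamma\in P_X}\sum_{k\geq1}\frac{l(\gamma)}{1-e^{-kl(\gamma)}}\,f(kl(\gamma)).
\end{equation}
\end{definition}

The following explicit formula is a form of the trace formula of \cite{GZ99}. We include the short proof.

\begin{lemma}
\label{formula}
For every $f\in C_c^\infty((0,\infty))$,
\begin{equation}
\label{formulaeq}
\int f\,d\mu_X=\sum_\rho\hat f(\rho),
\end{equation}
and the sum converges absolutely. If $f$ is supported in $[R,R+1]$ and $A\geq1$, then
\begin{equation}
\label{tail}
\sum_{\re(\rho)<-A}|\hat f(\rho)|\ll x^{-2A}\sup|f'''|.
\end{equation}
\end{lemma}

\textbf{Proof.} Three integrations by parts give $\hat f(\rho)=-\rho^{-3}\int f'''(l)e^{\rho l}\,dl$ for $\rho\neq0$. Since $\sum_{\rho\neq0}|\rho|^{-3}<\infty$ and $\re(\rho)<1$, this proves the absolute convergence and (\ref{tail}).

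On the line $\re(s)=2$, the product formula gives $Z_X'(s)/Z_X(s)=\int e^{-sl}\,d\mu_X(l)$. Differentiate this twice and compare with the Hadamard factorization of $Z_X$. The result is
$$\int l^2e^{-sl}\,d\mu_X(l)=\sum_\rho\frac{2}{(s-\rho)^3}=\sum_\rho\int_0^\infty l^2e^{(\rho-s)l}\,dl.$$
Put $u(l)=f(l)/l^2$, so that $u(l)=\frac1{2\pi i}\int_{\re(s)=2}\hat u(s)e^{-sl}\,ds$. Multiplying the displayed identity by $\hat u(s)/2\pi i$ and integrating over the line gives (\ref{formulaeq}). The sum and integral may be interchanged because $\hat u$ decays rapidly on the line, while $\sum_\rho|s-\rho|^{-3}\ll|s|^2$ there. $\square$

\

We will need to count closed geodesics in short intervals.

\begin{lemma}
\label{mass}
Assume that $\delta>1/2$, and fix $0<\eta<\frac{2\delta-1}{1+\delta}$. Then for $x^{-\eta}\leq h\leq1$,
\begin{equation}
\int\chi\left(\frac{l-R}{h}\right)d\mu_X(l)\asymp hx^{2\delta}.
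\end{equation}
\end{lemma}

\textbf{Proof.} The test function has transform $hx^{2s}\hat\chi(hs)$. In (\ref{formulaeq}), the zero $\delta$ contributes $hx^{2\delta}\hat\chi(h\delta)\asymp hx^{2\delta}$, and the other zeros with $\re(\rho)>1/2$ contribute $o(hx^{2\delta})$.

For $-2\leq\re(\rho)\leq1/2$ we have $|\hat\chi(h\rho)|\ll(1+h|\im(\rho)|)^{-3}$. By Theorem \ref{glz}, these zeros contribute
$$\ll hx\sum_{m\geq0}(1+m)^\delta(1+hm)^{-3}\ll hx\cdot h^{-1-\delta}=o(hx^{2\delta}).$$
Finally, $\eta<1/2$, so by (\ref{tail}) the remaining zeros contribute $O(x^{-4}h^{-3})=O(1)=o(hx^{2\delta})$. $\square$

\

A finitely generated subgroup $\Gamma_0\leq\Gamma$ has no parabolic elements, so it is also convex co-compact. We write $X_0=\Gamma_0\backslash\HH$.

\begin{lemma}
\label{domination}
For every finitely generated non-elementary subgroup $\Gamma_0\leq\Gamma$, there is a constant $C$ such that $\mu_{X_0}\leq C\mu_X$.
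\end{lemma}

\textbf{Proof.} Let $\pi:X_0\to X$ be the covering map. The distance between two distinct points in a fiber of $\pi$ is at least the systole of $X$, which is positive. Hence there is a constant $C$ such that every fiber meets the compact core of $X_0$ in at most $C$ points.

Fix $l>0$, and let $F_X(l)$ be the set of unit tangent vectors of $X$ that are fixed by the time-$l$ geodesic flow. This is a finite union of closed orbits, of total length $(1-e^{-l})\mu_X(\{l\})$. The differential of $\pi$ maps $F_{X_0}(l)$ into $F_X(l)$ and commutes with the flow. It is at most $C$-to-one on this set, because closed geodesics lie in the compact core. Comparing total lengths gives $\mu_{X_0}(\{l\})\leq C\mu_X(\{l\})$. $\square$

\section{Arithmetic Length Spectra}

A Fuchsian group is \emph{derived from a quaternion algebra} if it has finite index in the group obtained from the norm-one elements of an order in a quaternion algebra over a totally real number field $E\subset\reals$. Here the algebra is split at the identity place and ramified at all other real places. A Fuchsian group is \emph{arithmetic} if it is commensurable with such a group. See \cite{SK92}.

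Let $\Gamma_0$ be of arithmetic type. Passing to a subgroup of finite index does not change $\delta_0$, so \textbf{we assume from now on that $\Gamma_0$ is contained in a group derived from a quaternion algebra.} Let $\OO_E$ be the ring of integers of $E$, and let $\phi_1=\mathrm{id},\phi_2,\dots,\phi_d$ be the real embeddings of $E$. If $l$ is in the support of $\mu_{X_0}$, then $t(l)$ is the absolute value of the trace of an element of $\Gamma_0$. Therefore
\begin{equation}
\label{traces}
t(l)\in\OO_E,\qquad|\phi_j(t(l))|\leq2\quad(2\leq j\leq d).
\end{equation}
This is the only consequence of arithmeticity that we use.

\subsection{Frequencies Adapted to the Traces}

For $K\geq1$, define
$$\A_K=\left\{\alpha\in\OO_E:|\alpha|\leq K,\ |\phi_j(\alpha)|\leq\frac1{12d}\text{ for }2\leq j\leq d\right\}$$
and $\B_K=\{\alpha-\alpha':\alpha,\alpha'\in\A_K\}$. If $E=\mathbb{Q}$, then $\A_K=\intgr\cap[-K,K]$.

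\begin{lemma}
\label{frequencies}
We have $|\A_K|\gg K$, and distinct elements of $\B_K$ differ by at least $1$. For all $\alpha\in\A_K$ and all $l$ in the support of $\mu_{X_0}$,
\begin{equation}
\label{aligned}
\re\,e(\alpha t(l))\geq\frac12.
\end{equation}
\end{lemma}

\textbf{Proof.} The embeddings identify $\OO_E$ with a lattice in $\reals^d$, and $\A_K$ is its intersection with a symmetric box of volume $\asymp K$. The first claim follows from the counting form of Minkowski's convex body theorem.

The difference $\beta$ of two distinct elements of $\B_K$ is a nonzero element of $\OO_E$ with $|\phi_j(\beta)|<1$ for $j\geq2$. Its norm is a nonzero integer, so $|\beta|\geq1$.

Lastly, $\sum_{j=1}^d\phi_j(\alpha t(l))$ is an integer. By (\ref{traces}), the terms with $j\geq2$ have total size at most $2(d-1)/12d<1/6$. Thus $\alpha t(l)$ lies within $1/6$ of an integer, which gives (\ref{aligned}). $\square$

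\subsection{Additive Relations Between Lengths}

Let $\LL_x$ be the set of points of $[R,R+1]$ in the support of $\mu_{X_0}$, taken without multiplicity. By (\ref{traces}) and the norm argument just used, distinct traces differ by at least $4^{1-d}$. Hence $|\LL_x|\ll x$.

\begin{lemma}
\label{relations}
Fix an integer $p\geq1$, and set $B=2p\cdot4^p$. For $l_1,\dots,l_{2p}\in\LL_x$, put
$$y=l_1+\dots+l_p-l_{p+1}-\dots-l_{2p}.$$
Then either $y=0$ or $|y|\gg x^{-B}$. The number of tuples with $y=0$ is $O(x^p)$.
\end{lemma}

\textbf{Proof.} The number $u_i=e^{l_i/2}$ is a root of $z^2-t(l_i)z+1$, so it is an algebraic unit. The field $E'=E(u_1,\dots,u_{2p})$ is Galois over $E$, of degree at most $4^p$. An embedding of $E'$ that extends $\phi_1$ sends each $u_i$ to $u_i^{\pm1}$. By (\ref{traces}), every other embedding sends each $u_i$ to the unit circle.

Now $e^{y/2}$ is a product of the $u_i^{\pm1}$, so $e^{y/2}-1$ is an algebraic integer in $E'$. It has size $O(x^{2p})$ under each of the at most $4^p$ embeddings that extend $\phi_1$, and size at most $2$ under the others. If $y\neq0$, its norm is a nonzero integer. Hence $|e^{y/2}-1|\gg x^{-B}$, and so $|y|\gg x^{-B}$.

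We turn to the tuples with $y=0$. First note that $u_i\notin E$. Indeed, if $u_i\in E$ and $d=1$, then $u_i$ is a unit of $\intgr$. If $u_i\in E$ and $d\geq2$, then $\phi_2(u_i)$ is a real number on the unit circle. In both cases $u_i=\pm1$, which is false.

Let $G=\mathrm{Gal}(E'/E)$, and define characters $\psi_i:G\to\{\pm1\}$ by $\omega(u_i)=u_i^{\psi_i(\omega)}$ for $\omega\in G$. Then $\psi_i=\psi_j$ if and only if the quadratic extensions $E(u_i)$ and $E(u_j)$ coincide. If $y=0$, then orthogonality of characters gives, for each $i$,
$$1=\prod_{\omega\in G}\omega(e^{y/2})^{\psi_i(\omega)}=\prod_{j:\,\psi_j=\psi_i}u_j^{\pm|G|}.$$
Since $u_i>1$, the last product must involve some $j\neq i$. Therefore at most $p$ distinct fields occur among the $E(u_i)$.

If $E(u_i)=E(u_j)$, then $u_i/u_j$ is an algebraic integer of degree at most $2d$. Each of its conjugates is either $(u_i/u_j)^{\pm1}$ or lies on the unit circle, so all conjugates have modulus at most $e^{1/2}$. There are only $O(1)$ such algebraic integers. A tuple with $y=0$ is thus determined, up to $O(1)$ choices, by at most $p$ of its entries. Since $|\LL_x|\ll x$, there are $O(x^p)$ such tuples. $\square$

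\

We will apply this lemma through the Fej\'er kernel
\begin{equation}
\label{fejer}
W(y)=\left(\frac{\sin(y/2)}{y/2}\right)^2=\int_{-1}^1(1-|\xi|)e^{-i\xi y}\,d\xi.
\end{equation}

\begin{corollary}
\label{moments}
Let $D(\tau)=\sum_{l\in\LL_x}e^{i\tau l}$. With $p$ and $B$ as above and $T=x^{B+1}$,
\begin{equation}
\frac1T\int_{-T}^T|D(\tau)|^{2p}\,d\tau\ll x^p.
\end{equation}
\end{corollary}

\textbf{Proof.} The function $W$ is nonnegative, and it is bounded below by a positive constant on $[-1,1]$. By Fourier inversion, the left side is therefore
$$\ll\frac1T\int_\reals W(\tau/T)|D(\tau)|^{2p}\,d\tau=2\pi\sum_{l_1,\dots,l_{2p}\in\LL_x}\max(0,1-T|y|).$$
By Lemma \ref{relations}, only the $O(x^p)$ tuples with $y=0$ contribute when $x$ is large. $\square$

\section{Oscillating Test Functions}

For real $\alpha$ with $|\alpha|\geq1$ and for $0<h\leq1$, define
\begin{equation}
f_{\alpha,h}(l)=\chi\left(\frac{l-R}{h}\right)e(\alpha t(l)).
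\end{equation}
Since $t'(l)=\sinh(l/2)$, the transform of $f_{\alpha,h}$ is concentrated at heights near the interval
$$I=\{-2\pi\alpha\sinh(l/2):R\leq l\leq R+h\}.$$
Let $J$ be the set of real numbers within distance $h|\alpha|x$ of $I$. Using $\pi e^{1/2}<6$, we see that for large $x$,
\begin{equation}
\label{intervals}
|I|\leq3h|\alpha|x,\qquad I\subseteq\{3|\alpha|x\leq|\tau|\leq6|\alpha|x\},\qquad J\subseteq\{2|\alpha|x\leq|\tau|\leq7|\alpha|x\}.
\end{equation}

\begin{lemma}
\label{oscillation}
Fix $A,N\geq1$, and suppose that $-A\leq\re(s)\leq1$. Then
\begin{equation}
\label{stationary}
|\hat f_{\alpha,h}(s)|\ll x^{2\re(s)}(|\alpha|x)^{-1/2}.
\end{equation}
If $\im(s)\notin J$ and $r$ is the distance from $\im(s)$ to $I$, then also
\begin{equation}
\label{nonstationary}
|\hat f_{\alpha,h}(s)|\ll x^{2\re(s)}(hr)^{-N}.
\end{equation}
\end{lemma}

\textbf{Proof.} We have $\hat f_{\alpha,h}(s)=x^{2s}\int_0^ha(v)e^{i\Phi(v)}\,dv$, where
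$$a(v)=\chi(v/h)e^{v\re(s)},\qquad\Phi(v)=2\pi\alpha\,t(R+v)+v\im(s).$$
The amplitude satisfies $\sup|a|+\int|a'|\ll1$, and the phase satisfies
$$|\Phi''(v)|=\pi|\alpha|\cosh((R+v)/2)\geq|\alpha|x.$$
So (\ref{stationary}) is van der Corput's second derivative estimate \cite[Chapter VIII, \S1.2]{ES93}.

Suppose now that $\im(s)\notin J$, so that $r\geq h|\alpha|x$. Substitute $v=hw$ and write $\Phi(hw)=hr\Psi(w)$. On $[0,1]$ we have $|\Psi'|\geq1$, and for $j\geq2$,
$$|\Psi^{(j)}|\ll_j\frac{h^{j-1}|\alpha|x}{r}\leq1.$$
The function $a(hw)$ is supported in $(0,1)$, and each of its derivatives is bounded uniformly. Integrating by parts $N$ times gives (\ref{nonstationary}). $\square$

\

The next lemma turns a large geometric side into a large number of resonances.

\begin{lemma}
\label{spectral}
Fix $\sigma\in\reals$, $\eta>0$ and an admissible $b$. Suppose that $1\leq|\alpha|\leq x^2$ and $h^2|\alpha|x\geq x^\eta$. Let $n(J)$ be the number of resonances of $X$ with $\re(s)\geq\sigma$ and $\im(s)\in J$. Then
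\begin{equation}
\left|\int f_{\alpha,h}\,d\mu_X\right|\ll(|\alpha|x)^{-1/2}\left(x^{2b}\,n(J)+x^{2\sigma}h(|\alpha|x)^{1+\delta}\right)+1.
\end{equation}
\end{lemma}

\textbf{Proof.} Set $A=5+|\sigma|$, apply Lemma \ref{formula}, and divide the zeros into three classes.

First take the zeros with $\re(\rho)<-A$. The hypotheses give $h^{-1}\leq|\alpha|x\leq x^3$, so $\sup|f_{\alpha,h}'''|\ll x^9$. By (\ref{tail}), these zeros contribute $O(1)$.

Next take the zeros with $\re(\rho)\geq-A$ and $\im(\rho)\notin J$. For $j\geq0$, consider those for which the distance from $\im(\rho)$ to $I$ lies between $2^jh|\alpha|x$ and $2^{j+1}h|\alpha|x$. They have modulus $O(2^jx^3)$, so by Theorem \ref{zetafacts} there are $O(4^jx^6)$ of them. By (\ref{nonstationary}), the whole class contributes
$$\ll\sum_{j\geq0}4^jx^6\cdot x^2(2^jx^\eta)^{-N},$$
which is $O(1)$ if $N$ is large in terms of $\eta$.

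There remain the zeros with $\re(\rho)\geq-A$ and $\im(\rho)\in J$. By (\ref{intervals}), once $x$ is large these are all resonances with $\re(\rho)\leq b$. Exactly $n(J)$ of them have $\re(\rho)\geq\sigma$. Since $1\leq|J|\ll h|\alpha|x$, Theorem \ref{glz} shows that the number of the others is $O(h(|\alpha|x)^{1+\delta})$. Applying (\ref{stationary}) to each zero in this class completes the proof. $\square$

\section{Proof of Main Results}

We begin with Theorem \ref{windows}, for which a single test function suffices.

\

\textbf{Proof of Theorem \ref{windows}.} Take $\Gamma_0=\Gamma$. By Lemma \ref{frequencies}, the set $\A_K$ contains some $\alpha_0\geq1$ when $K$ is large enough. Fix such an $\alpha_0$. Given $T$ and $H$, define $x$ and $h$ by
$$2\pi\alpha_0\sinh(R/2)=T+\frac H2,\qquad h=\frac{H}{4T}.$$
We use the test function $f_{-\alpha_0,h}$, so that the left endpoint of $I$ is $T+H/2$. Then $x\asymp T$, and (\ref{intervals}) gives $\alpha_0x\leq T/2$. Hence $4h\alpha_0x\leq H/2$, and (\ref{intervals}) shows that $J\subseteq[T,T+H]$.

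We have $h\gg x^{-(1-\theta)}$ with $1-\theta<\frac{2\delta-1}{1+\delta}$, so Lemma \ref{mass} applies. Combined with (\ref{aligned}), it gives
$$\re\int f_{-\alpha_0,h}\,d\mu_X\gg hx^{2\delta}.$$
We also have $h^2\alpha_0x\gg x^{2\theta-1}$, and $\theta>1/2$ because $\delta<1$. So Lemma \ref{spectral} applies as well, and
$$hx^{2\delta}\ll x^{2b-\frac12}n(J)+hx^{2\sigma+\frac12+\delta}+1.$$
Since $\sigma<\frac\delta2-\frac14$, the last two terms are $o(hx^{2\delta})$. We conclude that
$$n(J)\gg hx^{2\delta+\frac12-2b}\asymp H\,T^{2\delta-\frac12-2b}.\ \square$$

\

\textbf{Proof of Theorem \ref{explicit}.} For $K\geq1$, consider the trigonometric polynomial
$$Q(y)=\frac1{|\A_K|}\Bigg|\sum_{\alpha\in\A_K}e(\alpha y)\Bigg|^2=\sum_{\beta\in\B_K}c_\beta\,e(\beta y).$$
It is nonnegative, and its coefficients satisfy $c_0=1$ and $0\leq c_\beta\leq1$. By Lemma \ref{frequencies}, $Q(t(l))\geq|\A_K|/4\gg K$ on the support of $\mu_{X_0}$. Applying Lemma \ref{domination}, and then Lemma \ref{mass} for $X_0$, we obtain
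\begin{equation}
\label{positivity}
\int\chi(l-R)Q(t(l))\,d\mu_X(l)\gg\int\chi(l-R)Q(t(l))\,d\mu_{X_0}(l)\gg Kx^{2\delta_0}.
\end{equation}
By Lemma \ref{mass} for $X$, the term $\beta=0$ contributes $O(x^{2\delta})$ to the left side. We choose $K=C_1x^{2(\delta-\delta_0)}$, with a constant $C_1\geq1$ so large that this term is at most half of the left side. Then
\begin{equation}
\label{harmonics}
\sum_{\beta\in\B_K\setminus\{0\}}\left|\int f_{\beta,1}\,d\mu_X\right|\gg Kx^{2\delta_0}.
\end{equation}

Given a large $T$, define $x$ by $T=14Kx=14C_1x^\lambda$. Every nonzero $\beta\in\B_K$ satisfies $1\leq|\beta|\leq2K\leq x^2$, so Lemma \ref{spectral} applies to $f_{\beta,1}$. By (\ref{intervals}), the corresponding interval $J$ lies in $[-T,T]$. Since $\B_K$ is $1$-separated, we have
$$|\B_K|\ll K,\qquad\sum_{\beta\in\B_K\setminus\{0\}}(|\beta|x)^{-1/2}\ll K^{1/2}x^{-1/2}\ll KT^{-1/2}.$$
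Inserting Lemma \ref{spectral} into (\ref{harmonics}) and dividing by $K$ gives
$$x^{2\delta_0}\ll T^{-\frac12}x^{2b}N_X(\sigma,T)+x^{2\sigma}T^{\frac12+\delta}+1.$$
The hypothesis on $\sigma$ says that $2\sigma+\lambda(\frac12+\delta)<2\delta_0$, so the last two terms are $o(x^{2\delta_0})$. Hence
$$N_X(\sigma,T)\gg T^{\frac12}x^{2(\delta_0-b)}\asymp T^{\frac12+\frac{2(\delta_0-b)}\lambda}.$$
The bound (\ref{arithbound}) is the case $\delta_0=\delta$, $b=1/2$. $\square$

\

\textbf{Proof of Theorem \ref{mainresult}.} If $\delta_0>3/4$, take $b=1/2$. If $\delta_0=3/4$, take an admissible $b<1/2$, which exists by \cite{BD18}. In both cases
$$\kappa=\delta_0-\frac14-b>0.$$
Let $p$ be the least integer with $(2p-1)\kappa\geq1$. Let $B=2p\cdot4^p$, and given a large $T$, define $x$ by $T=x^{B+1}$. We will bound the mean value of
$$S(\tau)=\int\chi(l-R)e^{-i\tau l}\,d\mu_X(l)$$
from below using closed geodesics, and from above using resonances. Note that $|S(\tau)|\ll x^{2\delta}$ for all real $\tau$, by Lemma \ref{mass}.

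For the lower bound, consider
$$F(l)=\sum_{l'\in\LL_x}W(T(l-l'))=\frac1T\int_{-T}^T\left(1-\frac{|\tau|}T\right)D(\tau)e^{-i\tau l}\,d\tau,$$
where the second expression comes from (\ref{fejer}). This function is nonnegative, and it is at least $1$ on $\LL_x$. As in (\ref{positivity}), Lemmas \ref{domination} and \ref{mass} give
\begin{equation}
\label{correlation}
x^{2\delta_0}\ll\int\chi(l-R)F(l)\,d\mu_X(l)\leq\frac1T\int_{-T}^T|D(\tau)||S(\tau)|\,d\tau.
\end{equation}
Set $V=x^{\frac12+\kappa}$. By Corollary \ref{moments}, the set where $|D(\tau)|>V$ contributes
$$\ll x^{2\delta}\,V^{1-2p}\,x^p=x^{2\delta+\frac12-(2p-1)\kappa}\leq x^{2\delta-\frac12}$$
to the right side of (\ref{correlation}). This is $o(x^{2\delta_0})$, because $2\delta-\frac12<\frac32\leq2\delta_0$. On the complementary set we bound $|D|$ by $V$, and conclude that
\begin{equation}
\label{meanlower}
\int_{-T}^T|S(\tau)|\,d\tau\gg Tx^{2\delta_0-\frac12-\kappa}=Tx^{2b+\kappa}.
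\end{equation}

For the upper bound, set $A=2(B+1)$ and apply Lemma \ref{formula} to $\chi(l-R)e^{-i\tau l}$ with $|\tau|\leq T$. The third derivative of this function is $O(T^3)$, and its transform at $\rho$ is $x^{2(\rho-i\tau)}\hat\chi(\rho-i\tau)$. Since $x^{-2A}=T^{-4}$, we get
$$|S(\tau)|\ll\sum_{\re(\rho)\geq-A}\frac{x^{2\re(\rho)}}{(1+|\im(\rho)-\tau|)^4}+\frac1T.$$
Integrate this over $[-T,T]$. The finitely many zeros with $\re(\rho)>b$ contribute $O(x^{2\delta})$. Each other zero contributes $O(x^{2b})$ if $|\im(\rho)|\leq2T$, and $O(x^{2b}T|\im(\rho)|^{-4})$ otherwise. By Theorem \ref{zetafacts}, the terms of the last kind sum to $O(x^{2b})$. Therefore
\begin{equation}
\label{meanupper}
\int_{-T}^T|S(\tau)|\,d\tau\ll x^{2\delta}+x^{2b}N_X(-A,2T).
\end{equation}

Since $x^{2\delta}=o(T)$, comparing (\ref{meanlower}) with (\ref{meanupper}) gives
$$N_X(-A,2T)\gg Tx^\kappa=T^{1+\frac{\kappa}{B+1}}.$$
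The theorem follows with $\sigma=-A$ and $c=\kappa/(2B+2)$. If $\delta_0>3/4$, both numbers depend only on $\delta_0$. $\square$

\

\textbf{Proof of Corollary \ref{moduli}.} Groups of arithmetic type with critical exponent close to $1$ are known to exist \cite{LB09}. We construct some directly, in a form that is convenient for gluing.

Fix a closed hyperbolic surface $Y$, of genus $g_Y$, whose fundamental group is derived from a quaternion algebra. Cut $Y$ along a nonseparating simple closed geodesic of length $\ell$. Glue $m$ copies of the result end to end, as in the associated infinite cyclic cover of $Y$. This gives a compact surface $Y_m$ of genus $m(g_Y-1)$, with two geodesic boundary components of length $\ell$. Attaching two funnels gives a surface $X_m=\Gamma_m\backslash\HH$ with $\Gamma_m\leq\pi_1(Y)$. Let $\delta_m$ be the critical exponent of $\Gamma_m$.

Let $u$ be the distance to $\partial Y_m$ on $Y_m$, extended by zero to $X_m$. Then $\int|\nabla u|^2\leq\mathrm{area}(Y_m)\ll m$. On the middle third of the copies we have $u\gg m$, so $\int u^2\gg m^3$. Here the implicit constants depend only on $Y$ and the chosen geodesic. The bottom of the spectrum of $X_m$ is thus $O(m^{-2})$, and Theorem \ref{zetafacts} shows that $\delta_m\to1$.

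Suppose that $\Gamma$ contains $\Gamma_m$, and apply Theorem \ref{explicit} with $\Gamma_0=\Gamma_m$ and $b=1/2$. Since $\delta_m\leq\delta<1$, we may fix $m$, depending only on $\epsilon$, so that for every such $\Gamma$,
$$\frac12+\frac{2\delta_m-1}{\lambda}>\frac32-\epsilon,\qquad\delta_m-\frac{\lambda(1+2\delta)}4>\frac14-\epsilon.$$
Then $N_X(\frac14-\epsilon,T)\geq T^{\frac32-\epsilon}$ for all large $T$.

Set $g_0=m(g_Y-1)+1$, and let $g\geq g_0$. Take any connected hyperbolic surface of genus $g-g_0$ with $n+2$ geodesic boundary components of lengths $\ell,\ell,L_1,\dots,L_n$. Glue its first two boundary components to those of $Y_m$ with arbitrary twists, and attach funnels to the others. The resulting surface lies in $\M_{g,n}(L_1,\dots,L_n)$, and its fundamental group contains a conjugate of $\Gamma_m$. These surfaces form the family obtained by fixing the $6g_0-8$ interior Fenchel-Nielsen coordinates of $Y_m$ and its two boundary lengths, which has codimension $6g_0-6$. $\square$

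\end{document}
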